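\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\poly}{poly}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Dimensionality Reduction for Clustering and\\ Low Rank Approximation in Every $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every fixed $p\in[0,\infty)$, any $n\times d$ matrix $A$ has a reweighted subset of $\poly(k/\epsilon)$ columns that preserves, to within $1\pm\epsilon$, the entrywise $\ell_p$ cost of fitting $A$ by \emph{every} $k$-dimensional subspace. The number of columns is independent of $n$ and $d$, they can be found in nearly linear time, and for $p=0$ the result holds over any field. This extends projection-cost preserving sketches from squared error to all of these losses.

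For clustering, it follows that $\poly(k/\epsilon)$ features preserve the cost of every partition under the $\ell_1$ and Hamming objectives, even though $\ell_1$ has no Johnson--Lindenstrauss lemma. For low rank approximation, sketching both sides leaves an instance of size $\poly(k/\epsilon)$. We obtain a $(1+\epsilon)$ approximation of rank $k$ in time $\tilde O(nd\poly(k)+(n+d)2^{\poly(k/\epsilon)})$ for every rational $p\ge0$. The earlier schemes known to us have an exponent of $n$ that grows with $k$, are doubly exponential in $k$, or increase the rank.

Finally, our dependence on $\epsilon$, namely $\epsilon^{-\max(2,p)}$, is optimal up to logarithms. The same lower bound shows that the known $O(k/\epsilon^2)$ features for $k$-means cannot be improved.
\end{abstract}

\section{Introduction}

One small sketch can serve a whole family of least squares problems. Cohen, Elder, Musco, Musco and Persu \cite{CEM15}, building on \cite{FSS13}, showed that any matrix has $O(k/\epsilon^2)$ columns which, once reweighted, preserve its squared distance from every $k$-dimensional subspace to within $1\pm\epsilon$. Principal component analysis and $k$-means clustering both search for such a subspace, so both can be solved on the sketch.

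Squared error is often the wrong loss. Data with outliers call for the entrywise $\ell_1$ loss, which gives robust PCA and $k$-medians. Categorical or sparsely corrupted data call for counting wrong entries, the $\ell_0$ loss, which gives $k$-modes and the rigidity of a matrix. For these losses even the best rank one approximation is NP-hard to find \cite{GV18}, so shrinking the input matters all the more. But the Euclidean theory rests on the singular value decomposition and the Pythagorean theorem, and neither is available.

\subsection{Big Picture}

We prove that cost preserving column subsets exist for every entrywise $\ell_p$ loss, with size independent of both dimensions of the matrix. To our knowledge, no such result was known for any $p\ne2$.

Two known barriers seem to point the other way. First, preserving the distances among $n$ points of $\ell_1$ requires $n^{\Omega(1)}$ dimensions \cite{BC05}. Our sketch does not preserve individual distances, only the cost of each rank $k$ fit. Second, the span of $\poly(k)$ columns of $A$ need not contain any $\ell_1$ approximation better than about $\sqrt k$ \cite{SWZ17}. However, the best subspace for a set of columns need not lie in their span, just as a coordinatewise median need not. The sampled columns are used to \emph{score} subspaces.

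Two lines of work come closest. Coresets for subspace approximation \cite{SW18,HV20} allow any power of the distance, but the distance is Euclidean. Coresets for multiple $\ell_p$ regression \cite{WY24} use the entrywise loss, but one factor of the low rank matrix is fixed in advance. Here the loss is entrywise and both factors vary.

\subsection{Dimensionality Reduction Results}

Our main result, Theorem \ref{thm:main}, selects
\[
\epsilon^{-\max(2,p)}\,\big(k\log(2/\epsilon)\big)^{O(1)}
\]
columns in time $nd\poly(k\log(nd))$. Throughout, constants and exponents may depend on $p$. The sketch applies under any constraint on the subspace. In particular it gives feature selection for $k$-medians in $\ell_1$ and for $k$-modes (Corollary \ref{cor:constrained}).

Applied to columns and then to rows, it gives a single approximation scheme for entrywise low rank approximation (Theorem \ref{thm:scheme}). Table \ref{tab} compares it with the earlier schemes known to us.

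\begin{table}[h]
\centering\small
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Loss}&\textbf{Reference}&\textbf{Error}&\textbf{Time}\\
\hline
\multicolumn{4}{|c|}{\textbf{Previous Work}}\\
\hline
$0<p<2$&\cite{BBB19}&$1+\epsilon$&$(nd)^{\poly(k/\epsilon)}$\\
$p=1$&\cite{MW21}&$1+\epsilon$, rank $3k$&$\poly(nd)+2^{\poly(k/\epsilon)}$\\
$p>2$&\cite{BBB19}&$3+\epsilon$&$(nd)^{f(k,\epsilon)}$\\
even $p>2$&\cite{ABH26}&$1+\epsilon$&$(nd)^{f(k,\epsilon)}$\\
$p=0$ over $\R$&\cite{CFG24}&$1+\epsilon$&$(nd)^{2^{\poly(k/\epsilon)}}$\\
$p=0$ over $\F_2$&\cite{BBB19,FGL20}&$1+\epsilon$&$(1/\epsilon)^{2^{O(k)}/\epsilon^2}(nd)^{1+o(1)}$\\
$p=0$ over $\F_2$&\cite{VVWZ23}&$1+\epsilon$, larger rank&$2^{\poly(k/\epsilon)}\poly(nd)$\\
\hline
\multicolumn{4}{|c|}{\textbf{Our Result}}\\
\hline
all of the above&Theorem \ref{thm:scheme}&$1+\epsilon$, rank $k$&$\tilde O\big(nd\poly(k)+(n+d)2^{\poly(k/\epsilon)}\big)$\\
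\hline
\end{tabular}
\caption{Algorithms for entrywise $\ell_p$ rank $k$ approximation, with $p$ fixed and rational.}
\label{tab}
\end{table}

We also prove that $\Omega(k\epsilon^{-\max(2,p)})$ columns are necessary, and that $\Omega(k/\epsilon^2)$ are necessary even for clustering (Theorem \ref{thm:lower}). At $p=2$ this matches the feature selection bound of \cite{CEM15}.

We do not determine the right power of $k$. Our exponent is not optimized, and at $p=2$ the bound of \cite{CEM15} is better than ours. Some power of $k$ is unavoidable in $\ell_1$, even for arbitrary maps. On $k+1$ points the $k$-medians costs include all pairwise distances, so \cite{BC05} forces dimension $k^{\Omega(1)}$. In Euclidean space, by contrast, random projection to $O(\log(k/\epsilon)/\epsilon^2)$ dimensions suffices for clustering \cite{MMR19}.

\subsection{Road Map}
\begin{description}
\item[Section \ref{sec:prelim}] Fix notation, write clustering as constrained low rank approximation, and construct two kinds of bases.
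\item[Section \ref{sec:sketch}] Define cost preserving sketches and state the main theorem.
\item[Section \ref{sec:sufficient}] Give a condition under which a set of columns can be halved at random.
\item[Section \ref{sec:sampling}] Find such a set by uniform sampling, and prove the main theorem.
\item[Section \ref{sec:application}] Derive the approximation scheme.
\item[Appendix \ref{sec:lower}] Prove the lower bound.
\end{description}

\section{Preliminaries}\label{sec:prelim}

\subsection{Entrywise Losses}

Fix $p\ge0$, and put $\bar p=\max(1,p)$ and $q=\max(2,p)$. If $p>0$, let $\F=\R$ and $\phi(t)=|t|^p$. If $p=0$, let $\F$ be any field, with $\phi(0)=0$ and $\phi(t)=1$ for $t\ne0$. In both cases $\phi(tt')=\phi(t)\phi(t')$. The letter $C$ denotes constants that depend only on $p$ and may change from line to line.

The matrix $A\in\F^{n\times d}$ has columns $a_1,\dots,a_d$. We allow row weights $\rho_i>0$ and column weights $\omega_j>0$, which equal $1$ in the usual problem. Unless stated otherwise, $U$ ranges over subspaces of $\F^n$ of dimension at most $k$. Define
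\[
\Phi(x)=\sum_i\rho_i\phi(x_i),\qquad
\dist(x,U)=\min_{u\in U}\Phi(x-u),\qquad
\cost(U)=\sum_j\omega_j\dist(a_j,U),
\]
and $\OPT=\min_U\cost(U)$. With unit weights and $p>0$, $\OPT$ is the least value of $\sum_{i,j}|A_{ij}-X_{ij}|^p$ over $X$ of rank at most $k$. All these minima are attained, by coercivity if $p>0$ and because there are finitely many values if $p=0$.

Subadditivity ($p\le1$) or convexity ($p>1$) gives
\begin{equation}\label{eq:tri}
\phi\Big(\sum_{l=1}^Nt_l\Big)\le N^{\bar p-1}\sum_l\phi(t_l),\qquad
\dist\Big(\sum_{l=1}^Nc_lx_l,\,U\Big)\le N^{\bar p-1}\sum_l\phi(c_l)\dist(x_l,U).
\end{equation}
The case $U=\{0\}$ is a bound on $\Phi$. Let $\Delta(x,b)=\phi(x+b)-\phi(x)$. Then
\begin{equation}\label{eq:diff}
|\Delta(x,b)|\le\phi(b)\quad(p\le1),\qquad
|\Delta(x,b)|\le C\big(|x|^{p-1}|b|+|b|^p\big)\quad(p>1).
\end{equation}
For $p>1$, consider separately whether $|b|\le\eta|x|$. This shows that, for all $p$ and $0<\eta\le1$,
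\begin{equation}\label{eq:young}
|\Delta(x,b)|\le C\big(\eta\,\phi(x)+\eta^{1-\bar p}\phi(b)\big).
\end{equation}

Running times count arithmetic operations and comparisons. Over the reals we also allow powers, and real roots of univariate polynomials, at unit cost. We do not track bit lengths.

\subsection{Clustering as Constrained Low Rank Approximation}

Following \cite{CEM15}, a \emph{constrained low rank approximation} problem asks to minimize $\cost(U)$ over a given family $\mathcal S$ of subspaces.

Regard the rows $A_1,\dots,A_n$ as data points, with unit weights. For a partition $\mathcal C$ of $[n]$ into at most $k$ clusters, let $U_{\mathcal C}$ consist of the vectors that are constant on each cluster. The coordinates of a center can be optimized separately, so
\[
\cost(U_{\mathcal C})=\sum_{Q\in\mathcal C}\ \min_{z\in\F^d}\ \sum_{i\in Q}\sum_{j=1}^d\phi(A_{ij}-z_j).
\]
This is the $k$-means objective for $p=2$, the $\ell_1$ $k$-medians objective for $p=1$, and the $k$-modes objective for $p=0$. Selecting columns means selecting features.

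\subsection{Two Kinds of Bases}

Given vectors $y_j$ with weights $\omega_j$, say that a set $S$ of indices \emph{$\lambda$-dominates} $j$ if
\[
y_j=\sum_{l\in S}c_ly_l\quad\text{with}\quad\omega_j\phi(c_l)\le\lambda\omega_l\ \text{ for all }l\in S.
\]
We omit $\lambda$ when it is $1$. The next two lemmas are versions of the classical maximum volume argument.

\begin{lemma}[Dominating Bases]\label{lem:dom}
Let weighted vectors $y_1,\dots,y_d$ span a space of dimension at most $K$.
\begin{enumerate}
\item Some linearly independent subset dominates every index. A linearly independent subset that $2^p$-dominates every index can be found in time $d\poly(K)$.
\item Draw $j_0,\dots,j_N$ independently and uniformly from $[d]$. With probability at least $1-K/(N+1)$, some set of at most $K$ of $j_1,\dots,j_N$ dominates $j_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Among bases of the span made of the given vectors, maximize $\phi(\det)\prod_l\omega_l$. By Cramer's rule, exchanging $y_l$ for $y_j$ multiplies this quantity by $\phi(c_l)\omega_j/\omega_l$, which is therefore at most $1$. For $p=0$, the greedy algorithm by weight finds this basis. For $p>0$, apply the barycentric spanner algorithm of \cite{AK08} to the vectors $\omega_j^{1/p}y_j$. In time $d\poly(K)$ it selects a basis in which all coefficients lie in $[-2,2]$.

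For the second part, apply the first to the $N+1$ draws. At most $K$ draws fail to be dominated by at most $K$ others, and the draws are exchangeable.
\end{proof}

\begin{lemma}[Auerbach Bases]\label{lem:auer}
Every subspace $U$ has a basis $(b_l)$ such that each $u=\sum_lt_lb_l$ satisfies $\phi(t_l)\Phi(b_l)\le\Phi(u)$ for all $l$.
\end{lemma}
\begin{proof}
Maximize $\phi(\det)/\prod_l\Phi(b_l)$ over bases of $U$. A maximum exists by scaling and compactness if $p>0$, and because there are finitely many values if $p=0$. Now exchange $b_l$ for $u$.
\end{proof}

\section{Cost Preserving Sketches}\label{sec:sketch}

\begin{definition}[Rank $k$ Cost Preserving Sketch]
Weights $\tilde\omega_1,\dots,\tilde\omega_d\ge0$ form a sketch with error $\epsilon$ if $\widetilde{\cost}(U)=\sum_j\tilde\omega_j\dist(a_j,U)$ satisfies
\[
(1-\epsilon)\cost(U)\le\widetilde{\cost}(U)\le(1+\epsilon)\cost(U)
\]
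for every $U$ of dimension at most $k$. The \emph{size} of the sketch is the number of nonzero weights.
\end{definition}

For $p=2$ this is a projection-cost preserving sketch in the sense of \cite{CEM15}, with additive constant zero.

\begin{theorem}\label{thm:main}
Fix $p\ge0$. There is a randomized algorithm that takes a weighted matrix $A\in\F^{n\times d}$, an integer $k\ge1$ and $0<\epsilon\le1/2$, and runs in time $nd\poly(k\log(nd))$. With probability at least $9/10$ it returns a rank $k$ cost preserving sketch with error $\epsilon$ and size at most
\[
C\,\epsilon^{-\max(2,p)}\big(k\log(2/\epsilon)\big)^C.
\]
\end{theorem}

\begin{corollary}[Constrained Approximation via Sketches]\label{cor:constrained}
Let $\mathcal S$ be any family of subspaces of dimension at most $k$. An $\alpha$-approximate minimizer over $\mathcal S$ for the sketch is a $\frac{1+\epsilon}{1-\epsilon}\alpha$-approximate minimizer for $A$. Moreover, the selected features preserve the cost of every partition of the rows into at most $k$ clusters.
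\end{corollary}
\begin{proof}
If $\tilde U$ is the approximate minimizer and $U\in\mathcal S$, then
\[
(1-\epsilon)\cost(\tilde U)\le\widetilde{\cost}(\tilde U)\le\alpha\,\widetilde{\cost}(U)\le(1+\epsilon)\alpha\cost(U).
\]
For the last statement, take $U=U_{\mathcal C}$ in the definition.
\end{proof}

\section{Sufficient Conditions}\label{sec:sufficient}

\subsection{Our Approach}

We shrink the matrix by repeated halving, as in \cite{Tal90}. In each round we choose a large set $J$ of columns and toss a coin for each, either deleting the column or doubling its weight. The difficulty is to control all subspaces at once, since $U$ has $nk$ parameters and $n$ is unbounded.

We show that the distances from $U$ to the columns in $J$ are approximately determined by $\poly(k\log d/\eta)$ bits at accuracy $\eta$. Each column is split into a low dimensional part and a residual $e_j$ that does not depend on $U$. The \emph{change} in loss from $\Phi(e_j)$ to $\dist(a_j,U)$ can then be estimated from a few rows, sampled from a distribution that depends on $U$. Representing an unknown factor by a small sketch is the idea behind the algorithms of \cite{BBB19}. Estimating only a change in loss, and discarding unusually large residual entries, comes from active regression \cite{CD21,MMWY22}.

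Naming a sampled row would cost $\log n$ bits. To avoid this, we compare the sampling distribution with a fixed distribution built from the residuals. Where the first is much larger than the second, the residuals are negligible and the row needs no name. Everywhere else, a change of measure costs only $O(\log(d/\eta))$ bits per row.

\subsection{Anchored Columns Can Be Halved}

\begin{definition}[Anchored Columns]\label{def:anchor}
Let $\kappa\ge\max(k,2)$. A set $J\subseteq[d]$ is \emph{$\kappa$-anchored} if there are a set $S\subseteq[d]$ with $|S|\le\kappa$ and decompositions
\[
a_j=\sum_{l\in S}c_{jl}a_l+e_j\qquad(j\in J)
\]
such that, for all $j\in J$, $l\in S$ and $U$,
\[
\omega_j\phi(c_{jl})\le\kappa\omega_l,\qquad
\omega_j\Phi(e_j)\le\frac{\kappa}{d}\OPT,\qquad
\omega_l\dist(a_l,U)\le\frac{\kappa}{d}\cost(U).
\]
\end{definition}

If $\cost(U)=0$, every reweighting preserves it. In this section we therefore consider only subspaces of positive cost, and we assume $d\ge3$.

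\begin{lemma}[Halving]\label{lem:halve}
If $J$ is $\kappa$-anchored and $\sigma_j$ are independent uniform signs, then
\[
\E\sup_U\frac{\big|\sum_{j\in J}\sigma_j\omega_j\dist(a_j,U)\big|}{\cost(U)}\le(\kappa\log d)^C\,d^{-1/q}.
\]
\end{lemma}

This follows from a covering bound in which $n$ does not appear.

\begin{lemma}[Covering]\label{lem:cover}
Let $J$ be $\kappa$-anchored. There is a factor $\kappa'\le\kappa^C$ such that, with $r=\kappa'\cost(U)/d$, the vectors
\[
f(U)=\big(\omega_j\dist(a_j,U)/r\big)_{j\in J}
\]
lie in $[0,1]^J$. For $0<\eta\le1$, they can be covered by $\exp\big(C\eta^{-q}\kappa^3\log^2(d\kappa/\eta)\big)$ balls of radius $\eta$ in the maximum norm.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:halve}]
Let $N_t$ be the covering number at radius $2^{-t}$. Dudley's chaining inequality \cite{BLM13} gives, for any integer $T\ge0$,
\[
\E\sup_U|\langle\sigma,f(U)\rangle|\le d\,2^{-T}+C\sqrt d\sum_{t=0}^T2^{-t}\sqrt{\ln(2N_t)}.
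\]
Choose $2^T$ within a factor $2$ of $d^{1/q}$. As $q\ge2$, each of the $O(\log d)$ terms is $O(d^{1-1/q}\kappa^{3/2}\log(d\kappa))$. Multiply by $r/\cost(U)=\kappa'/d$.
\end{proof}

\subsection{Proof of the Covering Bound}

It suffices to cover at radius $O(\eta)$. If $p>0$, multiply row $i$ by $\rho_i^{1/p}$ and column $j$ by $\omega_j^{1/p}$. This lets us assume that all weights are $1$, so that $|c_{jl}|^p\le\kappa$. For $p=0$ we keep the weights.

\paragraph{A bounded parametrization.}
Fix $U$. For $l\in S$, let $z_l$ be $a_l$ minus a nearest point of $U$. Put $g_j=e_j+\sum_lc_{jl}z_l$. Then $a_j-g_j\in U$, so
\[
\dist(a_j,U)=\Phi(g_j+u_j)\le\Phi(g_j)
\]
for some $u_j\in U$. By \eqref{eq:tri}, $\Phi(u_j)\le2^{\bar p}\Phi(g_j)$. By Definition \ref{def:anchor} and \eqref{eq:tri}, for a suitable $C$ the number $r_0=\kappa^C\cost(U)/d$ bounds each of
\[
\omega_j\Phi(e_j),\quad\omega_j\Phi(g_j),\quad\omega_j\Phi(u_j),\quad\omega_l\Phi(z_l),\quad\omega_j\phi(c_{jl})\Phi(z_l).
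\]
Set $r=(2\kappa)^{\bar p}r_0$. Then $f(U)\in[0,1]^J$.

Let $b_1,\dots,b_k$ be the basis from Lemma \ref{lem:auer}, padded with zero vectors. If $p>0$, scale the nonzero ones so that $\Phi(b_l)=r_0$, and let $T_j=[-1,1]^k$. If $p=0$, let
\[
T_j=\{t\in\F^k:\ t_l=0\text{ whenever }\omega_j\Phi(b_l)>r_0\}.
\]
In both cases $u_j=\sum_lt_lb_l$ for some $t\in T_j$. Let $Z$ be the matrix whose columns are the $z_l$ followed by the $b_l$. It has at most $2\kappa$ columns, and we denote its rows by $Z_i$. Writing $y=(c_j,t)$, we have
\begin{equation}\label{eq:param}
\dist(a_j,U)=\min_{t\in T_j}\Phi(e_j+Zy).
\end{equation}

A nonzero vector $x$ defines a distribution on rows, with probabilities $\rho_i\phi(x_i)/\Phi(x)$. Let $\mu$ be the average of these distributions over the nonzero columns of $Z$. Let $\pi$ be their average over the nonzero residuals $e_j$. In either case, use the uniform distribution if there are no such vectors. Note that $\pi$ does not depend on $U$.

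Each column $x$ of $Z$ and its coefficient $y_x$ satisfy $\omega_j\phi(y_x)\Phi(x)\le r_0$. So \eqref{eq:tri} gives
\begin{equation}\label{eq:rowbound}
\omega_j\rho_i\,\phi(Z_iy)\le r\mu_i\qquad\text{for all }i,\ j\in J,\ t\in T_j.
\end{equation}
In particular, $\omega_j\Phi(Zy)\le r$.

\paragraph{Rows that need no name.}
Let $L=d\eta^{-\bar p}$. Call row $i$ \emph{heavy} if $\mu_i>L\pi_i$. The heavy rows have total $\pi$-measure at most $1/L$. Let $e_j^\circ$ be $e_j$ with its heavy entries set to zero. Since $\rho_i\phi(e_{ij})\le d\pi_i\Phi(e_j)$,
\[
\omega_j\Phi(e_j-e_j^\circ)\le\eta^{\bar p}r.
\]
We also have $\omega_j\Phi(e_j^\circ+Zy)=O(r)$. By \eqref{eq:young}, replacing $e_j$ with $e_j^\circ$ thus changes $\omega_j\Phi(e_j+Zy)$ by $O(\eta r)$. It changes $\omega_j\Phi(e_j)$ by at most $\eta r$. Hence \eqref{eq:param} gives
\begin{equation}\label{eq:change}
f_j(U)=\frac{\omega_j\Phi(e_j)}{r}+\min_{t\in T_j}\sum_i\frac{\omega_j\rho_i}{r}\,\Delta(e^\circ_{ij},Z_iy)\ \pm\ O(\eta).
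\end{equation}
Rows with $\mu_i=0$ contribute nothing, by \eqref{eq:rowbound}.

Give row $i$ the \emph{label} $*$ if it is heavy, and the label $i$ otherwise. The label alone determines $(e^\circ_{ij})_{j\in J}$, with no reference to $U$.

\begin{claim}\label{cl:list}
There are an integer $s=O(\eta^{-q}k\log(d\kappa/\eta))$ and, for each sequence of $s$ labels, a list of at most
\[
\Lambda=\exp\big(O(\eta^{-q}\kappa^3\log^2(d\kappa/\eta))\big)
\]
vectors in $\R^J$, with the following property. Neither $s$ nor the lists depend on $U$. For every $U$, if $s$ rows are drawn independently from $\mu$, then with probability at least $1/2$ the list for their labels contains a vector within $C\eta$ of $f(U)$ in the maximum norm.
\end{claim}

\paragraph{Change of measure.}
We first deduce the lemma from the claim. Define a distribution $\nu$ on labels by $\nu(i)=\pi_i/2$ and $\nu(*)=1/2$. Whatever $U$ is, a row drawn from $\mu$ receives each label with probability at most $2L$ times its $\nu$-probability. So the label sequences whose lists approximate $f(U)$ have $\nu^{\otimes s}$-measure at least $\frac12(2L)^{-s}$.

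Suppose $f(U_1),\dots,f(U_P)$ are pairwise more than $2C\eta$ apart. One list approximates at most $\Lambda$ of them. Averaging over $\nu^{\otimes s}$ gives $\frac12(2L)^{-s}P\le\Lambda$. A maximal separated set is a cover, so Lemma \ref{lem:cover} follows.

It remains to prove the claim. We use the following observation several times.
\begin{quote}
$(\dagger)$\quad If each of at most $d$ quantities is a monotone function of the same real parameter, and each takes at most $h$ values, then together they take at most $dh$ values.
\end{quote}
For example, round the first term of \eqref{eq:change} down to a multiple of $\eta$. As $r$ varies, the resulting vector takes $O(d/\eta)$ values. So we need only list approximations to the second term.

\begin{proof}[Proof of Claim \ref{cl:list} for $p>0$]
For $\mu_i>0$, let $\tau_i=(r\mu_i)^{-1/p}$, $x_{ij}=\tau_ie^\circ_{ij}$ and $\zeta_i=\tau_iZ_i$. The sum in \eqref{eq:change} equals $\E_{i\sim\mu}\Delta(x_{ij},\zeta_iy)$. We have $\E_{i\sim\mu}|x_{ij}|^p\le1$, and $|\zeta_iy|\le1$ by \eqref{eq:rowbound}. Every entry of $\zeta_i$ lies in $[-1,1]$, because $|Z_{il}|^p\le2\kappa\mu_ir_0\le\mu_ir$.

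Call $x$ \emph{large} if $|x|^p>\eta^{-\bar p}$. For large $x$ and $|b|\le1$, \eqref{eq:young} gives $|\Delta(x,b)|\le2C\eta|x|^p$. Define $\psi(x,b)=0$ for large $x$ and $\psi(x,b)=\Delta(x,b)$ otherwise. Replacing $\Delta$ by $\psi$ changes the expectation by $O(\eta)$. By \eqref{eq:diff},
\[
|\psi(x_{ij},\zeta_iy)|\le C\eta^{1-q},\qquad
\E_{i\sim\mu}\,\psi(x_{ij},\zeta_iy)^2\le C\eta^{2-q}.
\]
For $p>1$, the second bound uses $|x|^{2p-2}\le1+\eta^{2-q}|x|^p$, which holds for $|x|\le1/\eta$. By Bernstein's inequality, for fixed $j$ and $t$ the average over $s$ samples is within $\eta$ of its expectation, except with probability $2\exp(-\Omega(s\eta^q))$.

If $x,x'$ are not large and $|b|,|b'|\le2$, then
\[
|\psi(x,b)-\psi(x',b')|\le C\eta^{1-\bar p}\big(|x-x'|+|b-b'|\big)^{\min(1,p)}.
\]
So there is a mesh size $\xi=(\eta/\kappa)^C$ at which rounding $t$, the entries of $\zeta_i$, and any $x_{ij}$ that is not large changes $\psi$ by at most $\eta$. We always round toward zero. Take a union bound over the at most $d(3/\xi)^k$ pairs of an index $j$ and a grid point $t$. For $s$ as in the claim, with probability at least $1/2$, the sample average is then accurate to $O(\eta)$ for all $j\in J$ and all $t\in T_j$. So is its minimum over $t$.

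Fix the labels, and count the possible rounded data. Each sampled $\zeta_i$ has at most $(3/\xi)^{2\kappa}$ roundings. For each sampled row, record for every $j$ either that $x_{ij}$ is large or its rounded value. Given the label, this record depends only on $\tau_i$, and each coordinate is monotone in it. By $(\dagger)$ there are at most $d(\kappa/\eta)^C$ records. The $c_j$ are fixed, so these data determine the estimated minima. The list therefore has size $\exp(O(s\kappa\log(d\kappa/\eta)))$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:list} for $p=0$]
Let $\beta_{ij}=\min\{1,\omega_j\rho_i/(r\mu_i)\}$. If $Z_iy\ne0$, the truncation is inactive by \eqref{eq:rowbound}. If $Z_iy=0$, then $\Delta(e^\circ_{ij},Z_iy)=0$. So the sum in \eqref{eq:change} equals $\E_{i\sim\mu}\,\beta_{ij}\Delta(e^\circ_{ij},Z_iy)$, an average of numbers in $[-1,1]$.

Fix $j$ and a sample of $s$ rows. The sampled values depend on $t$ only through which of the $s$ affine equations
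\begin{equation}\label{eq:system}
e^\circ_{ij}+Z_i(c_j,t)=0
\end{equation}
hold. The set of equations that hold is determined by a maximal independent subset, which has at most $k$ members. There are thus at most $(s+1)^k$ such sets. Symmetrization and the maximal inequality for finitely many sign sums \cite{BLM13} bound the expected largest sampling error, over all $j$ and $t\in T_j$, by
\[
2\sqrt{2\ln\big(2d(s+1)^k\big)/s}.
\]
For $s$ as in the claim this is at most $\eta/2$. So with probability at least $1/2$ all errors are at most $\eta$. Round each sampled $\beta_{ij}$ down to a multiple of $\eta$, which adds error at most $\eta$.

Now fix the labels. By $(\dagger)$, each sampled row has $O(d/\eta)$ possible rounded vectors $(\beta_{ij})_j$. Applying $(\dagger)$ to each parameter $\Phi(b_l)/r_0$, the family $(T_j)_j$ has at most $(2d)^k$ possibilities.

Since $\beta_{ij}\ge0$, minimizing over $t$ means finding a subsystem of \eqref{eq:system} of maximum weight that is solvable in $T_j$. As $T_j$ is a coordinate subspace, solvability is determined by which minors of the $s\times(k+1)$ augmented matrix vanish. Over all $j$ there are at most $d(s+1)^{k+1}$ minors. They are fixed polynomials of degree at most $k+1$ in the at most $2\kappa s$ sampled entries of $Z$.

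Over any field, $D$ polynomials of degree at most $\delta$ in $v$ variables have at most $\binom{D\delta+v}{v}\le(D\delta+1)^v$ zero patterns \cite{RBG01}. The list therefore has size $\exp(O(s\kappa k\log(d\kappa/\eta)))$.
\end{proof}

\section{Column Sampling}\label{sec:sampling}

We now find a large anchored set. Uniform samples suffice, as they do in the Euclidean algorithm of \cite{CMM17}.

\subsection{Most Columns Are Insensitive}

Let $U^*$ be optimal. Write $a_j=u_j^*+e_j^*$, where $u_j^*$ is a nearest point of $U^*$. Then $\sum_j\omega_j\Phi(e_j^*)=\OPT$. Bounding the influence of a column through its projection onto $U^*$ follows \cite{VX12}.

\begin{lemma}\label{lem:sens}
For $0<\beta<1$, all but at most $2\beta d$ columns satisfy
\[
\omega_j\dist(a_j,U)\le(2k/\beta)^C\cost(U)/d\qquad\text{for every }U.
\]
\end{lemma}
\begin{proof}
The statement is trivial if $d<k/\beta$. Otherwise let $T=\lfloor\beta d/k\rfloor\ge\beta d/(2k)$. Remove a dominating basis from the vectors $u_j^*$, then one from the remaining vectors, and so on, $T$ times. This removes at most $\beta d$ indices. Each remaining $j$ is dominated by each of $T$ disjoint sets of size at most $k$. By \eqref{eq:tri},
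\[
\omega_j\dist(u_j^*,U)\le\frac{k^{\bar p-1}}{T}\sum_l\omega_l\dist(u_l^*,U)
\le\frac{k^{\bar p-1}}{T}\,2^{\bar p-1}\big(\cost(U)+\OPT\big).
\]
At most $\beta d$ indices have $\omega_j\Phi(e_j^*)>\OPT/(\beta d)$. For all other remaining $j$, apply \eqref{eq:tri} to $a_j=u_j^*+e_j^*$ and use $\OPT\le\cost(U)$.
\end{proof}

\subsection{One Round}

Let $d$ be the current number of columns, assumed larger than a constant. Set
\[
\gamma=1/\ln^2d,\qquad K=\lceil4k/\gamma\rceil,\qquad K'=\lceil2K/\gamma\rceil.
\]
All draws below are independent and uniform, regardless of the weights.

\begin{enumerate}
\item \textbf{Fit.} Let $B$ consist of $K$ random columns. For each $j$, find $v_j$ with
\[
\Phi(a_j-Bv_j)\le K^C\min_v\Phi(a_j-Bv).
\]
If $n\le k+1$, instead let $B$ be the identity and $v_j=a_j$. Put $e'_j=a_j-Bv_j$. Let $J_1$ consist of the $\lceil d/2\rceil$ indices with smallest $\omega_j\Phi(e'_j)$.
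\item \textbf{Anchor.} Draw $K'$ indices from $J_1$. With respect to the weighted vectors $v_j$, find a linearly independent set $S$ of drawn indices that $2^p$-dominates all drawn indices. Let $J$ consist of those $j\in J_1$ that are $2^pK^{\bar p}$-dominated by $S$.
\item \textbf{Halve.} For each $j\in J$ independently, either delete column $j$ or double $\omega_j$, with equal probability.
\end{enumerate}

Because $S$ is independent, testing membership in $J$ takes one small linear system per column. Section \ref{sec:regression} supplies the regressions of Step 1, with total failure probability at most $\gamma$ and time $n\poly(K\log(nd))$ per column. It uses only the case $n\le k+1$ of Theorem \ref{thm:main}, in which no regression is performed, so the argument is not circular.

\begin{lemma}\label{lem:round}
With probability at least $1-7\gamma$, a round deletes at least $d/12$ columns and multiplies every $\cost(U)$ by a factor within $1\pm(k\log d)^Cd^{-1/q}$.
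\end{lemma}
\begin{proof}
We first show that, except with probability $3\gamma$,
\begin{equation}\label{eq:fit}
\omega_j\Phi(e'_j)\le(k\log d)^C\,\OPT/d\qquad\text{for all }j\in J_1.
\end{equation}
This is trivial if $n\le k+1$. Otherwise we argue as in \cite{CGK17}. Apply Lemma \ref{lem:dom} to the vectors $u_j^*$. By Markov's inequality, except with probability $\gamma$, at least $3d/4$ indices are dominated by at most $k$ of the drawn indices. Except with probability $\gamma$, the drawn indices also satisfy
\[
\sum_l\omega_l\Phi(e_l^*)\le\frac{K}{\gamma}\cdot\frac{\OPT}{d}.
\]
At least $3d/4$ indices have $\omega_j\Phi(e_j^*)\le4\OPT/d$. So at least $d/2$ indices both satisfy this bound and are dominated. For such an index, with dominating coefficients $c_l$,
\[
a_j-\sum_lc_la_l=e_j^*-\sum_lc_le_l^*.
\]
By \eqref{eq:tri}, its weighted distance from the span of $B$ is at most $(k+1)^{\bar p-1}(4+K/\gamma)\OPT/d$. If the regressions succeed, \eqref{eq:fit} follows.

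In Step 2, the $v_j$ span a space of dimension at most $K$. By Lemma \ref{lem:dom} and Markov's inequality, except with probability $\gamma$, at least half of $J_1$ is dominated by sets of at most $K$ drawn indices. Express those drawn vectors through $S$. By \eqref{eq:tri}, every such index is $2^pK^{\bar p}$-dominated by $S$. Hence $|J|\ge d/4$.

Next apply Lemma \ref{lem:sens} with $\beta=\gamma/(4K')$. Since $|J_1|\ge d/2$, each draw is exceptional with probability at most $4\beta$. So except with probability $\gamma$, every $l\in S$ satisfies
\[
\omega_l\dist(a_l,U)\le(k\log d)^C\cost(U)/d\qquad\text{for all }U.
\]
For $j\in J$, write $v_j=\sum_{l\in S}c_{jl}v_l$. Then
\[
a_j=\sum_{l\in S}c_{jl}a_l+e_j,\qquad e_j=e'_j-\sum_{l\in S}c_{jl}e'_l.
\]
Since $S\subseteq J_1$, \eqref{eq:tri} and \eqref{eq:fit} show that $J$ is $\kappa$-anchored with $\kappa\le(k\log d)^C$.

Step 3 adds $\sum_{j\in J}\sigma_j\omega_j\dist(a_j,U)$ to $\cost(U)$. Lemma \ref{lem:halve} and Markov's inequality give the error bound, except with probability $\gamma$. By Hoeffding's inequality, fewer than $|J|/3$ columns are deleted with probability at most $e^{-d/72}\le\gamma$.
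\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m_0$ be the size bound in the theorem. Perform rounds while more than $m_0$ columns remain. Abort if a round deletes fewer than a twelfth of them.

Counting backward from $t=0$, the $t$-th last round starts with at least $m_0(12/11)^t$ columns. So the failure bounds of Lemma \ref{lem:round} always sum to at most
\[
7\sum_{t\ge0}\big(\ln m_0+t\ln(12/11)\big)^{-2}=O(1/\log m_0).
\]
The error bounds sum to $O\big((k\log m_0)^Cm_0^{-1/q}\big)$. If the constant in the definition of $m_0$ is large enough, these sums are at most $1/10$ and $\epsilon/2$, respectively. The product of the distortions then lies within $1\pm\epsilon$.

A round takes time $\poly(k\log(nd))$ times the size of the current matrix, and these sizes decrease geometrically.
\end{proof}

\subsection{Regression}\label{sec:regression}

\begin{lemma}\label{lem:reg}
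Let $B\in\F^{n\times K}$, $a\in\F^n$ and $0<\epsilon\le1/2$, with arbitrary row weights. Each of the following can be done in time $n\poly(K\log n)$, with success probability $9/10$.
\begin{enumerate}
\item Select and reweight $\poly(K/\epsilon)$ rows so that $\Phi(a-Bv)$ is preserved to within $1\pm\epsilon$ for all $v$.
\item Find $v$ for which $\Phi(a-Bv)$ is within a factor $(2K)^C$ of the minimum.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:main}, with rank $K$, to $[B\ a]^\top$. This matrix has $K+1$ rows, which we give unit weights, and its columns have weights $\rho_i$. For $v\in\F^K$, let $H_v=\{(x,x\cdot v):x\in\F^K\}$. Modulo $H_v$, the column $(B_i,a_i)$ equals $(a_i-B_iv)$ times $(0,\dots,0,1)$. Therefore
\[
\dist\big((B_i,a_i),H_v\big)=\phi(a_i-B_iv)\cdot\dist\big((0,\dots,0,1),H_v\big).
\]
The last factor is positive and does not depend on $i$. This proves the first part.

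For the second, take $\epsilon=1/2$, leaving at most $(2K)^C$ weighted equations. Find an independent set $S$ of their rows $B_l$ that $2^p$-dominates all of them, say $B_i=\sum_{l\in S}c_{il}B_l$. Solve $B_lv=a_l$ for $l\in S$. If $g=a-Bv^*$ is an optimal residual for the small system, then
\[
a_i-B_iv=g_i-\sum_{l\in S}c_{il}g_l.
\]
By \eqref{eq:tri}, each equation contributes at most $(2K)^C$ times the optimum of the small system. Sum over its equations and use the first part.
\end{proof}

The loss of a candidate $v$ can be evaluated directly. Keeping the best of $O(\log(1/\delta))$ trials thus reduces the failure probability to $\delta$. Step 1 of a round uses $\delta=\gamma/d$.

\section{Application to Unconstrained Low Rank Approximation}\label{sec:application}

\begin{theorem}\label{thm:scheme}
Fix a rational $p\ge0$. Let $\F=\R$, or let $p=0$ and $\F$ be a fixed finite field. Given $A\in\F^{n\times d}$, $k$ and $0<\epsilon\le1/2$, one can find, with probability at least $2/3$, a matrix $X$ of rank at most $k$ with
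\[
\sum_{i,j}\phi(A_{ij}-X_{ij})\le(1+\epsilon)\,\OPT
\]
in time $nd\poly(k\log(nd))+(n+d)\log(nd)\,2^{\poly(k/\epsilon)}$.
\end{theorem}
\begin{proof}
First, weighted low rank and regression instances with $m$ entries can be solved exactly in time $2^{\poly(m)}$. Over a finite field, use exhaustive search. Over the reals, we use the following fact \cite[Chapters 13--14]{BPR06}. For a system of $N$ polynomial constraints of constant degree in $N$ unknowns, one can decide feasibility, find a solution, and find a minimizer of a linear objective if one exists, with $N^{O(N)}$ operations. For $p=a/b>0$, the unknowns are the entries of the factors, together with $w_{ij}\ge0$ satisfying $w_{ij}^{2b}=(A_{ij}-X_{ij})^{2a}$. For $p=0$, try every set of entries on which $X$ is required to agree with $A$.

Together with Lemma \ref{lem:reg} and repetition, this gives $(1+\epsilon)$-approximate regression with failure probability at most $1/(10(n+d))$. Now proceed as follows.
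\begin{enumerate}
\item Sketch the columns of $A$, obtaining a weighted matrix $A'$.
\item Sketch the columns of $A'^\top$, obtaining a weighted submatrix $A''$ of $A$. Both of its dimensions are $\poly(k/\epsilon)$.
\item Solve the problem for $A''$ exactly. Let $V$ be the row space of the solution.
\item Regress each row of $A'$ on $V$, obtaining $X'$. Let $U$ be the column space of $X'$.
\item Regress each column of $A$ on $U$, obtaining $X$.
\end{enumerate}
The optimum does not change under transposition. By Corollary \ref{cor:constrained} for the second sketch, $V$ is a $(1+O(\epsilon))$-approximate row space for $A'$. So $X'$, and hence $U$, is a $(1+O(\epsilon))$-approximate solution for $A'$. By the same corollary for the first sketch, $U$, and hence $X$, is a $(1+O(\epsilon))$-approximate solution for $A$. Rescale $\epsilon$.

The total failure probability is at most $3/10$. The stated time covers two sketches, one small instance and $n+d$ regressions.
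\end{proof}

\section{Open Questions}

The main question left open is the dependence on $k$. Do $\tilde O(k/\epsilon^2)$ columns suffice for $p\le2$, as they do at $p=2$? Even $k$-medians in $\ell_1$ would be interesting.

Our running time is nearly linear in $nd$, and it would be useful to replace $nd$ by the number of nonzero entries. Finally, we use the identity $\phi(tt')=\phi(t)\phi(t')$ throughout. We do not know what the best sketch size is for losses without this property, such as the Huber loss.

\appendix
\section{Lower Bound for Column Selection}\label{sec:lower}

The lower bound holds even if the sketch may add a constant to every cost, as is allowed in \cite{CEM15}. The exponent $\max(2,p)$ also appears for multiple regression in \cite{WY24}.

\begin{theorem}\label{thm:lower}
Let $k\ge2$, and let $\epsilon$ be smaller than a constant depending on $p$. There is an unweighted matrix for which any weights $\tilde\omega\ge0$ and real number $c$ satisfying
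\[
\big|\widetilde{\cost}(U)+c-\cost(U)\big|\le\epsilon\cost(U)\qquad\text{for all }U
\]
must include $\Omega(k\epsilon^{-\max(2,p)})$ nonzero weights. If the inequality is required only for the clustering subspaces $U_{\mathcal C}$, then $\Omega(k/\epsilon^2)$ nonzero weights are still needed for some matrix.
\end{theorem}

\begin{proof}
A \emph{gadget with exponent $h$} is a matrix with $D\ge\epsilon^{-h-1}$ columns, together with a family of subspaces of dimension at most $2$. In suitable units, every column must have distance $O(1)$ from every member of the family. For two members $U,U'$, write $\delta_j=\dist(a_j,U')-\dist(a_j,U)$. We require the following.
\begin{itemize}
\item[(A)] Some pair has $\delta_j\in[1/2,2]$ for all $j$.
\item[(B)] For every $w\in\R^D_{\ge0}$ with $m\ge1$ nonzero entries, some pair has
\[
\sum_jw_j\delta_j=\Omega\Big(m^{-1/h}\sum_jw_j\Big)\qquad\text{and}\qquad\Big|\sum_j\delta_j\Big|=O(m).
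\]
\end{itemize}

\emph{From a gadget to the bound.} Place $g=\lfloor k/2\rfloor$ copies of the gadget on disjoint rows and columns. Choosing one member in each block gives a subspace of dimension at most $k$ and cost $O(gD)$. The distance of each column is computed within its own block. For two such subspaces, the difference of the sketched costs and the difference of the true costs agree up to $O(\epsilon gD)$, since $c$ cancels.

Suppose the sketch has $m$ nonzero weights. Let $g'$ be the number of blocks whose total weight is below $D/8$. Use (A) in those blocks, and equal subspaces in the others. The true difference is at least $g'D/2$ and the sketched difference is at most $g'D/4$. So $g'=O(\epsilon g)\le g/4$.

At most $g/4$ blocks have more than $4m/g$ nonzero weights. Use (B) in the at least $g/2$ blocks of neither kind. This gives
\[
gD\,(g/m)^{1/h}=O(m+\epsilon gD).
\]
If $m\le\epsilon gD$, it follows that $m=\Omega(g\epsilon^{-h})$. Otherwise $m>\epsilon gD\ge g\epsilon^{-h}$.

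It remains to give the gadgets. Both have a parameter $M$, and we compute distances in the limit $M\to\infty$. For fixed $D$ the families are finite, so (A) and (B) hold for all large $M$.

\emph{A clustering gadget with $h=2$.} The rows are the $2^D$ vectors of $\{0,1\}^D$, together with $M$ extra copies of the all-zeros vector and $M$ of the all-ones vector. We use partitions into two clusters, one containing the extra all-zeros rows and the other containing all, or all but $2^D$, of the extra all-ones rows. In the limit, the optimal centers are the all-zeros and all-ones vectors. The distance of a column is then its number of disagreements with the assigned centers. We measure it in units of $2^D$.

Moving $2^D$ all-ones rows to the other cluster raises each distance by $1$, which gives (A). For (B), write a row $x\in\{0,1\}^D$ as a sign vector $\sigma=2x-1$. Let $\chi$ be the sign of $\sum_jw_j\sigma_j$, with ties counted as positive. Compare assigning these rows according to $\chi$ and according to $-\chi$. Then $\delta_j=\E[\sigma_j\chi]$. This vanishes outside the support of $w$ and is at most $1$ in absolute value. By Khintchine's inequality,
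\[
\sum_jw_j\delta_j=\E\Big|\sum_jw_j\sigma_j\Big|=\Omega(\|w\|_2)=\Omega\Big(m^{-1/2}\sum_jw_j\Big).
\]
A direct sum of these clustering subspaces is again a clustering subspace. This proves the second statement, and the first for $p\le2$.

\emph{A gadget with $h=p$, for $p>2$.} Let $\mathbf e_0,\dots,\mathbf e_{D+1}$ be unit vectors, and let $a_j=M\mathbf e_0+\mathbf e_j$ for $1\le j\le D$. If $u_0=0$, the distance from $a_j$ to the line through $M\mathbf e_0+u$ tends to $\Phi(\mathbf e_j-u)$.

For (A), compare $u=0$ with $u=\mathbf e_{D+1}$. For (B), let $t=m^{-1/p}$, and compare the vectors $u$ that equal $t$ and $-t$ on the support of $w$ and vanish elsewhere. Both have $\Phi(u)=1$. Outside the support $\delta_j=0$, and on it
\[
\delta_j=(1+t)^p-(1-t)^p\in[2t,\,2^p].\qedhere
\]
\end{proof}

\end{document}
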